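\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Prime varieties of Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A variety of Lie algebras is prime if, whenever it lies in a product of two varieties, it lies in one of the factors. We determine all prime varieties over a field of characteristic $0$. Apart from the Abelian variety and the variety of all Lie algebras, they are generated by the Grassmann envelopes of the simple linearly compact Lie superalgebras, which were listed by V.\,G.~Kac. This is the Lie analog of A.\,R.~Kemer's classification of verbally prime varieties, and it needs no restriction on dimension or growth. In particular, every proper prime variety has exponentially bounded codimensions. We also prove a Nullstellensatz: a proper variety lies in a power of a nonzero finitely based variety $\mathcal U$ if and only if all its prime subvarieties lie in $\mathcal U$. As a consequence, every system of Lie identities is equivalent, up to extensions, to a finite subsystem.
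\end{abstract}

\maketitle

\section{Introduction}

Formulas for the growth of polynomial identities rest on structure theory. For a finite dimensional Lie algebra, M.\,V.~Zaicev~\cite{ZaiLie} expressed the PI-exponent through a Levi decomposition and irreducible factors, and A.\,S.~Gordienko~\cite{Gordienko} simplified this formula and applied it to algebras with derivations and group actions. In the associative case finite dimension is not needed. Every PI-algebra has exponentially bounded codimensions~\cite{Regev}, and A.\,R.~Kemer~\cite{Kemer} found the building blocks of all varieties: the proper verbally prime varieties are generated by the Grassmann envelopes of finite dimensional simple superalgebras.

No such description has been available for arbitrary Lie algebras with an identity. Their codimensions can grow faster than any exponential function~\cite{MishGrowth, Petrogradsky}. The standard examples are products of varieties, so one should first ask which varieties cannot be split by a product. We call them prime.

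The closest earlier results assume either slow growth or a particular identity. Yu.\,P.~Razmyslov~\cite{Razmyslov} showed that a simple Lie algebra with exponentially bounded codimensions acquires a proper subalgebra of finite codimension after an extension of scalars. Engel varieties were proved to be nilpotent by S.\,P.~Mishchenko~\cite{MishEngel} under the same growth assumption and by E.\,I.~Zelmanov~\cite{Zelmanov} in general. A.\,V.~Iltyakov~\cite{Iltyakov} proved that the identities of a finite dimensional Lie algebra have a finite basis.

In Section~\ref{SectionMain} we formulate the classification of prime varieties (Theorem~\ref{TheoremPrime}), the Nullstellensatz (Theorem~\ref{TheoremNull}), and the finite basis theorem up to extensions (Theorem~\ref{TheoremFinite}). We deduce them from one existence statement, Theorem~\ref{TheoremExist}, which is proved in Sections~\ref{SectionAux}--\ref{SectionProof}. The proofs of Theorems~\ref{TheoremPrime}, \ref{TheoremNull}, and~\ref{TheoremExist} do not use Kac's classification.

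Section~\ref{SectionAux} adapts three known tools: Razmyslov's bound for weak identities, the symmetrization argument of~\cite{Zelmanov}, and W.\,S.~Martindale's central closure~\cite{Martindale}. In Section~\ref{SectionDeg} we consider multilinear maps that vanish as soon as finitely many scalar forms vanish. This is a variant of the notion of strength from commutative algebra~\cite{AnanyanHochster, ESS}. In Section~\ref{SectionProof} we study a polynomial of the least degree that has this property in some representation. We show that the enveloping algebra of that representation is spanned by products of bounded length, and then a dimension count produces a subalgebra of finite codimension.

\section{Varieties and superalgebras}\label{SectionDef}

Throughout, $F$ is a field of characteristic $0$. A variety $\mathcal V$ of Lie algebras over $F$ is determined by its multilinear identities. It is \textit{proper} if it has a nonzero identity. Its $n$th \textit{codimension} $c_n(\mathcal V)$ is the dimension of the space of multilinear Lie polynomials in $x_1,\ldots,x_n$ modulo the identities. See~\cite{Bahturin} for background.

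The \textit{product} $\mathcal U\mathcal W$ consists of the algebras $L$ that have an ideal $I\in\mathcal U$ with $L/I\in\mathcal W$. By $\mathcal U^k$ we denote the class of algebras with a chain of ideals $L=I_0\supseteq\dots\supseteq I_k=0$ whose factors belong to $\mathcal U$. A nonzero variety $\mathcal V$ is \textit{prime} if $\mathcal V\subseteq\mathcal U\mathcal W$ implies $\mathcal V\subseteq\mathcal U$ or $\mathcal V\subseteq\mathcal W$.

Let $u$ and $v$ be multilinear Lie polynomials. The span $v(L)$ of the values of $v$ is an ideal of $L$, since inner derivations preserve it. Denote by $u\circ v$ the result of substituting copies of $v$ in disjoint sets of variables for the variables of $u$. Then $u\circ v$ vanishes on $L$ if and only if $u$ vanishes on $v(L)$. Hence $\mathcal V\ne0$ is prime if and only if its multilinear non-identities are closed under $\circ$.

When we deal with superspaces, all subspaces, subalgebras, and ideals are graded, and elements and maps are taken homogeneous. Multilinear maps are composed and multiplied by the sign rule. In particular, multilinear polynomials can be evaluated in superalgebras. Let $E=E_0\oplus E_1$ be the unital Grassmann algebra on countably many generators. A multilinear polynomial vanishes on a Lie superalgebra $L$ if and only if it vanishes on the superalgebra $E\otimes L$, and if and only if it vanishes on the \textit{Grassmann envelope} $(E_0\otimes L_0)\oplus(E_1\otimes L_1)$. If $L$ is defined over an extension of $F$, then $\var L$ denotes the variety over $F$ generated by this envelope.

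A topological Lie superalgebra is \textit{linearly compact} if its underlying space is a direct product of finite dimensional discrete spaces. It is \textit{simple} if it is non-Abelian and has no closed ideals other than $0$ and itself. Finite dimensional simple Lie algebras and superalgebras are included.

\begin{example}\label{ExampleW}
Let $W(m|m')$ be the Lie superalgebra of formal vector fields in $m$ even and $m'$ odd variables, and let $d=m+m'$. A multilinear Lie monomial in fields $x_i=\sum_a x_i^a\partial_a$, $1\leqslant i\leqslant n$, from its Grassmann envelope is a linear combination of the expressions
$$(\partial^{\alpha_1}x_1^{a_1})\cdots(\partial^{\alpha_n}x_n^{a_n})\,\partial_a,\qquad |\alpha_1|+\dots+|\alpha_n|=n-1.$$
Hence $c_n(\var W(m|m'))\leqslant d^{\,n+1}2^{(d+1)n}$.
\end{example}

\begin{example}\label{ExampleS}
Let $S$ be a simple linearly compact Lie superalgebra. If $v$ is not an identity of $S$, then $v(S)$ is dense in $S$. Therefore $\var S$ is prime. By the realization theorem (see~\cite[Section~1]{Kac98}), $S$ embeds in some $W(m|m')$. Thus $\var S$ is proper.
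\end{example}

\section{The classification and its consequences}\label{SectionMain}

\subsection{Formulation of the theorems}

\begin{theorem}\label{TheoremPrime}
A proper variety of Lie algebras over a field $F$ of characteristic $0$ is prime if and only if it is the variety of all Abelian algebras or equals $\var S$, where $S$ is a simple linearly compact Lie superalgebra over an algebraically closed extension of $F$.
\end{theorem}

Together with Examples~\ref{ExampleW} and~\ref{ExampleS}, this gives an analog of A.~Regev's theorem.

\begin{corollary}
Every proper prime variety has exponentially bounded codimensions.
\end{corollary}

\begin{theorem}\label{TheoremNull}
Let $\mathcal V$ be a proper variety and let $\mathcal U\ne0$ be a variety defined by finitely many identities. Then $\mathcal V\subseteq\mathcal U^k$ for some $k$ if and only if every prime subvariety of $\mathcal V$ is contained in $\mathcal U$.
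\end{theorem}

\begin{theorem}\label{TheoremFinite}
Let $\mathcal V$ be a proper variety.
\begin{enumerate}
\item There are finitely many prime subvarieties of $\mathcal V$ such that every prime subvariety of $\mathcal V$ lies in one of them.
\item Some finite set of identities of $\mathcal V$ defines a variety $\mathcal V_0$ with the same prime subvarieties as $\mathcal V$. Consequently, for every finitely based $\mathcal U\supseteq\mathcal V$ there is $k$ with $\mathcal V_0\subseteq\mathcal U^k$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every proper variety $\mathcal V$ there exists $m$ with the following property. For each $D$ there is $k$ such that every algebra in $\mathcal V$ has a chain of ideals of length $k$ whose factors satisfy all identities of $\var W(m|m)$ of degree at most $D$.
\end{corollary}
\begin{proof}
By Theorems~\ref{TheoremPrime} and~\ref{TheoremFinite}, all prime subvarieties of $\mathcal V$ lie in one variety $\var W(m|m)$. Apply Theorem~\ref{TheoremNull}.
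\end{proof}

\begin{remark}
We do not prove that $k$ can be chosen independently of $D$ or of $\mathcal U$. In particular, Theorem~\ref{TheoremFinite} does not settle the Specht problem for Lie algebras.
\end{remark}

\begin{remark}
No superalgebra in Kac's lists satisfies a linearized Engel identity. Hence, by Theorem~\ref{TheoremNull}, an Engel variety is solvable, and so it is nilpotent by~\cite{Higgins}. Thus the theorem of~\cite{Zelmanov} is a special case of our results. We use one of its ideas, but not the theorem itself.
\end{remark}

The following statement will be proved at the end of Section~\ref{SectionProof}.

\begin{theorem}\label{TheoremExist}
Let $\mathcal V$ be a proper variety. Let $u_1,u_2,\ldots$ be a sequence of multilinear Lie polynomials of degree at least $2$ in which every term occurs infinitely often. Suppose that no $v_k:=u_1\circ\dots\circ u_k$ is an identity of $\mathcal V$. Then there is a simple linearly compact Lie superalgebra $S$ over an algebraically closed extension of $F$ such that $\var S\subseteq\mathcal V$ and no $u_i$ vanishes on $S$.
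\end{theorem}

\subsection{Reduction to Theorem~\ref{TheoremExist}}

\begin{proof}[Proof of Theorem~\ref{TheoremPrime}]
The Abelian variety is clearly prime, and $\var S$ is prime by Example~\ref{ExampleS}. Conversely, let $\mathcal V$ be proper, prime, and non-Abelian. Its identities are spanned by polynomials with coefficients in a countable subfield $F_0$, which we may take to be algebraically closed in $F$. Arrange all multilinear non-identities of degree at least $2$ with coefficients in $F_0$ in a sequence, repeating each infinitely often. Theorem~\ref{TheoremExist}, applied over $F_0$, gives a superalgebra $S$ over a field $K\supseteq F_0$ whose identities with coefficients in $F_0$ are exactly those of $\mathcal V$.

The ring $F\otimes_{F_0}K$ is a domain. Extend the scalars of $S$ to the algebraic closure of its field of fractions and complete. The resulting superalgebra $S'$ is simple, because $K$ is algebraically closed. Since $F$ and $K$ are linearly disjoint over $F_0$, the identities of $S'$ over $F$ are spanned by those of $S$ over $F_0$. Hence $\var S'=\mathcal V$.
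\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremNull}]
Let $\mathcal U$ be defined by multilinear polynomials $g_1,\ldots,g_s$. Their degrees are at least $2$. If $\mathcal V\subseteq\mathcal U^k$, then the $k$-fold composition $g_i\circ\dots\circ g_i$ is an identity of $\mathcal V$. Hence $g_i$ is an identity of each prime subvariety.

Conversely, suppose that all prime subvarieties of $\mathcal V$ lie in $\mathcal U$. By Theorem~\ref{TheoremExist} for the constant sequence $g_i$, some composition $g_i\circ\dots\circ g_i$ is an identity of $\mathcal V$. Thus for $L\in\mathcal V$ the chain $L\supseteq g_1(L)\supseteq g_1(g_1(L))\supseteq\cdots$ reaches $0$ in a bounded number of steps. Refine each factor in the same way by $g_2$, then by $g_3$, and so on. All the terms obtained are ideals of $L$, and the final factors lie in $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremFinite}]
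We use Kac's classification of simple finite dimensional~\cite[Theorem~5]{Kac77} and infinite dimensional~\cite[Theorem~6.3]{Kac98} linearly compact Lie superalgebras over an algebraically closed field of characteristic $0$; see also~\cite{CantariniKac}. Only the following features of the lists are needed.
\begin{itemize}
\item They consist of finitely many exceptional algebras, the family $D(2,1;t)$, and finitely many series indexed by integers. Only one series, $SKO(m,m+1;t)$, has a further parameter.
\item For each $d$, the members of the series contain $\mathfrak{sl}_d$ for all but finitely many values of the integer indices.
\item For $D(2,1;t)$, and for $SKO(m,m+1;t)$ with $m$ fixed, the structure constants in a suitable topological basis lie in $\mathbb Q[t]$, provided that finitely many rational values of $t$ are treated separately. (For $SKO$, solve the divergence equation using a fixed section of the odd Laplacian.) All other algebras are defined over $\mathbb Q$.
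\end{itemize}

Fix a nonzero multilinear identity $f$ of $\mathcal V$. Substitution of $e_{12},e_{23},\ldots$ in a suitable order shows that $f$ fails in $\mathfrak{sl}_d$ for $d>\deg f$. So $f$ can hold only in finitely many single algebras and in members of finitely many families $S_t$. For a family, the parameters for which a given set of identities holds are the zeros of an ideal of $F[t]$. Since $F[t]$ is Noetherian, finitely many identities of $\mathcal V$ exclude all $S$ with $\var S\not\subseteq\mathcal V$. Together with Theorems~\ref{TheoremPrime} and~\ref{TheoremNull}, this proves~(2); the case $\mathcal V=0$ is trivial.

If the ideal of $F[t]$ determined by $\mathcal V$ is nonzero, the family contributes finitely many varieties. If it is zero, all $\var S_t$ lie in the variety obtained for $t$ transcendental over $F$, and that variety lies in $\mathcal V$. This proves~(1).
\end{proof}

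\section{Auxiliary lemmas}\label{SectionAux}

In Sections~\ref{SectionAux} and~\ref{SectionDeg}, the ground field is any field $K$ of characteristic $0$.

\subsection{Weak identities}

We regard the free Lie algebra as a subspace of the free unital associative algebra $K\langle X\rangle$. A \textit{weak T-ideal} is an ideal $Q\subseteq K\langle X\rangle$ that is stable under substitutions of Lie polynomials for the variables. Let $c_n(Q)$ be the dimension of the multilinear part of degree $n$ of $K\langle X\rangle/Q$.

Let $\rho\colon L\to B$ be a homomorphism of a Lie superalgebra to an associative superalgebra. Every multilinear $r\in K\langle X\rangle$ of degree $n$ defines a map $L^{\otimes n}\to B$. If this map is zero, $r$ is a \textit{weak identity}. The weak identities are the multilinear elements of a weak T-ideal.

The first lemma is due to Razmyslov~\cite{Razmyslov}. We recall its proof.

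\begin{lemma}\label{LemmaEntire}
If $Q\ne0$, then $\sum_n c_n(Q)t^n/n!$ is an entire function.
\end{lemma}
\begin{proof}
The ideal $Q$ contains a multilinear polynomial involving the word $x_d\cdots x_1$. Order multilinear words lexicographically. A word that begins with its greatest letter is the leading word of the left-normed commutator of its letters. Hence a word containing $d$ consecutive blocks of this kind with decreasing first letters is congruent modulo $Q$ to a combination of smaller words. So we need only count the words in which every prefix has fewer than $d$ right-to-left maxima.

Let $\varphi_j$ be the exponential generating function of the words in which every prefix has at most $j$ right-to-left maxima. Splitting a word at its greatest letter gives $\varphi_0=1$ and $\varphi_j'=\varphi_j\varphi_{j-1}$. Thus all $\varphi_j$ are entire.
\end{proof}

\begin{lemma}\label{LemmaDoubling}
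Let $Q\ne0$ and $D\in\mathbb N$. There are no infinite sequences of integers $m_i\geqslant1$, $k_i\geqslant0$, $a_i\geqslant1$ such that
\begin{gather*}
2m_i\leqslant m_{i+1}\leqslant 2m_i+D,\qquad k_{i+1}\leqslant 2k_i+D,\\
\binom{2m_i}{m_i}a_i^2\leqslant Da_{i+1},\qquad a_i\leqslant D^{m_i+k_i}c_{m_i}(Q).
\end{gather*}
\end{lemma}
\begin{proof}
We have $m_i\geqslant2^{i-1}$ and $m_i+k_i=O(2^i)$. The numbers $\alpha_i=a_i/m_i!$ satisfy $\alpha_{i+1}\geqslant\alpha_i^2/(Dm_{i+1}^D)$. Since $\sum_i2^{-i}\log(Dm_i^D)$ converges, the sequence $2^{-i}\log\alpha_i$ is bounded below. Hence $c_{m_i}(Q)/m_i!\geqslant\varepsilon^{m_i}$ for some $\varepsilon>0$ and all $i$. This contradicts Lemma~\ref{LemmaEntire}.
\end{proof}

The next lemma is a version of the usual staircase argument.

\begin{lemma}\label{LemmaStair}
Let $U$ be a space of operators of finite rank on a superspace $M\ne0$. If a nonzero multilinear polynomial vanishes on $U$, then $\dim Uy<\infty$ for some homogeneous $y\in M$, $y\ne0$.
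\end{lemma}
\begin{proof}
Suppose the contrary. We may assume that the polynomial involves $x_d\cdots x_1$. Fix $y_0\ne0$ and choose homogeneous $c_1,\ldots,c_d\in U$ successively. Let $M_i$ be the span of $y_0$ and of its images under products of distinct elements among $c_1,\ldots,c_{i-1}$. The conditions $c_jc_iM_i=0$ for $j<i$ confine $c_i$ to a subspace of finite codimension. Hence we can satisfy them with $y_i:=c_iy_{i-1}\ne0$. Now $c_d\cdots c_1y_0\ne0$, while the product in any other order annihilates $y_0$. This is a contradiction.
\end{proof}

\subsection{Nilpotent values}

The following lemma isolates the symmetrization argument of~\cite{Zelmanov}.

\begin{lemma}\label{LemmaNil}
For all $k,q$ there exists $N$ with the following property. Let $A$ be a unital associative superalgebra, let $V$ be a superspace, and let $\omega\colon V^{\otimes k}\to A$ be a homogeneous linear map. Extend $\omega$ to $E\otimes V$ by $E$-linearity. Suppose that each value of $\omega$ on homogeneous elements of $E\otimes V$ generates an ideal of $E\otimes A$ with zero $q$th power. Then the image of $\omega$ generates an ideal of $A$ with zero $N$th power.
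\end{lemma}
\begin{proof}
For a finite set $I$, let $e_I^+$ and $e_I^-$ be the sum and the alternating sum of its permutations. Suppose $|I_0|=q^2$. The left ideal of the group algebra of the symmetric group on $I_0$ generated by all $e_I^\pm$ with $I\subseteq I_0$, $|I|=q$, is stable under conjugation, so it is two-sided. It is the whole algebra, because every Young diagram with $q^2$ boxes has a row or a column of length at least $q$.

Put $N=q^{2^k}$, and let $\mu$ be a nonzero element of an $(S_N)^k$-module. Apply the previous paragraph to the $k$ factors in turn, with sets $I_1\supseteq\dots\supseteq I_k=I$, $|I|=q$. We get $(e_{I_1}^{\varepsilon_1}\otimes\dots\otimes e_{I_k}^{\varepsilon_k})\mu\ne0$ for some signs $\varepsilon_\ell$. Each $e_{I_\ell}^{\varepsilon}$ is a left multiple of $e_I^{\varepsilon}$. Therefore
\begin{equation}\label{EqSym}
(e_I^{\varepsilon_1}\otimes\dots\otimes e_I^{\varepsilon_k})\mu\ne0 .
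\end{equation}

Fix homogeneous $b_i\in A$ and consider
$$\mu=\omega(z_{11},\ldots,z_{1k})\,b_1\cdots b_{N-1}\,\omega(z_{N1},\ldots,z_{Nk})$$
as a function of even elements $z_{i\ell}\in E\otimes V$. The $\ell$th copy of $S_N$ permutes $z_{1\ell},\ldots,z_{N\ell}$. If the conclusion fails, then $\mu\ne0$ for some $b_i$, since odd arguments can be multiplied by distinct Grassmann generators. Take $I$ and $\varepsilon_\ell$ as in~\eqref{EqSym}.

Put $c_\ell=\sum_{i\in I}g_{i\ell}z_{i\ell}$, where the $g_{i\ell}$ are monomials in disjoint sets of new Grassmann generators, of degree $2$ if $\varepsilon_\ell=+$ and of degree $1$ otherwise. Replace the factors of $\mu$ with numbers $i\in I$ by $\omega(c_1,\ldots,c_k)$. By the hypothesis, the result is $0$. On the other hand, it equals $\pm\prod g_{i\ell}$ times the value of the left-hand side of~\eqref{EqSym}. This is a contradiction.
\end{proof}

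\subsection{Prime superalgebras}

Let $A$ be a unital associative superalgebra that is \textit{prime}, i.e.\ the product of two nonzero graded ideals is nonzero. Martindale's construction~\cite{Martindale}, applied to graded ideals and even bimodule maps, gives a field $C\supseteq K$ and a prime $C$-superalgebra $B=CA$, the \textit{central closure} of $A$ (see~\cite{Fosner} and~\cite[Section~3]{Razmyslov}). Every nonzero ideal of $B$ meets $A$, and every even bimodule map from an ideal of $B$ to $B$ is multiplication by an element of $C$. The superalgebra $B\otimes_CB^{\mathrm{op}}$ acts on $B$ by $(p\otimes q)b=(-1)^{|q||b|}pbq$.

\begin{lemma}\label{LemmaMartindale}
Every nonzero ideal of $B\otimes_CB^{\mathrm{op}}$ contains an element $p\otimes q\ne0$ with homogeneous $p$ and $q$. In particular, the action on $B$ is faithful.
\end{lemma}
\begin{proof}
Choose in the ideal a nonzero homogeneous $\sum_{i=1}^tp_i\otimes q_i$ with homogeneous $p_i$, $q_i$ and the least $t$. The $p_i$ are linearly independent, and so are the $q_i$. Suppose $t>1$. Put $y=p_1$, $y'=p_2$, $\varepsilon=|y|+|y'|$. Multiply the tensor on both sides by elements of $B\otimes1$. The minimality of $t$ shows that
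$$\sum_j a_jyc_j\mapsto\sum_j(-1)^{\varepsilon|c_j|}a_jy'c_j$$
is a well-defined map $ByB\to B$. If $\varepsilon$ is even, then $y'\in Cy$, which is impossible. If $\varepsilon$ is odd, computing the image of $yby$ in two ways gives $yby'=(-1)^{|b|+|y|}y'by$ for all homogeneous $b$. Hence
$$yby'cy'=(-1)^{|b|+|c|}\,y'(by'c)y=-\,yby'cy'.$$
Thus $yBy'By'=0$, contrary to primeness.
\end{proof}

\section{Degenerate multilinear maps}\label{SectionDeg}

Fix a superspace $L$. For a superspace $M$ and a finite set $X$ of variables, let $M[X]=\Hom(L^{\otimes X},M)$. In particular, $M[\varnothing]=M$. The elements of $K[X]$ are called \textit{forms}. A form and a map in disjoint sets of variables can be multiplied. We call $b\in M[X]$ \textit{degenerate} if it is a finite sum
\begin{equation}\label{EqDeg}
b=\sum_j\lambda_jb_j,\qquad \lambda_j\in K[X\setminus X_j],\quad b_j\in M[X_j],\quad X_j\subsetneq X .
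\end{equation}
For one variable this means that $b$ has finite rank. Denote by $\overline{M}[X]$ the quotient of $M[X]$ by the degenerate maps. The \textit{type} of~\eqref{EqDeg} is the tuple $(n_{|X|-1},\ldots,n_0)$, where $n_i$ is the number of $j$ with $|X_j|=i$. Types are well ordered lexicographically.

For a finite set $\Lambda$ of forms, each in a nonempty subset of $X$, let $Z(\Lambda)\subseteq L^{\otimes X}$ be the common kernel of the contractions with these forms. A \textit{specialization} of a map is obtained by fixing at least one of its arguments.

\begin{lemma}\label{LemmaDeg}
\begin{enumerate}
\item A map $b\in M[X]$ vanishes on $Z(\Lambda)$ if and only if $b=\sum_{\lambda\in\Lambda}\lambda b_\lambda$ for some maps $b_\lambda$.
\item For each $Y\subseteq X$, choose maps in $M[Y]$ whose classes form a basis of $\overline{M}[Y]$. Then each $b\in M[X]$ is a unique finite linear combination of the chosen maps whose coefficients are forms in the complementary variables.
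\item The image of a degenerate map is contained in the sum of the images of finitely many of its specializations.
\item The natural map $\bigoplus_{Y\subseteq X}\overline{M}[Y]\otimes\overline{M'}[X\setminus Y]\to\overline{M\otimes M'}[X]$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A linear map vanishes on $Z(\Lambda)$ if and only if it factors through the direct sum of the contractions.

(2) Existence follows by induction on $|X|$. Given a nontrivial relation, take a maximal $Y$ such that a chosen map in $M[Y]$ has a nonzero coefficient. Fix the arguments outside $Y$ so that this coefficient does not vanish. For every other set that occurs, the coefficients depend on a variable from $Y$, so the corresponding terms become degenerate. We obtain a nontrivial relation in $\overline{M}[Y]$, which is impossible.

(3) Use induction on the type of~\eqref{EqDeg}. Suppose that $|X_1|$ is maximal and $\lambda_1\ne0$. Fix values $c$ of the variables outside $X_1$ with $\lambda_1(c)\ne0$. The specialization $b(c,\cdot)$ is a linear combination of the $b_j$ with $X_j=X_1$, in which $b_1$ occurs, plus a degenerate map. Hence, for a suitable scalar $\gamma$, the map $b'=b-\gamma\lambda_1b(c,\cdot)$ has an expression of smaller type. Apply the induction hypothesis to $b'$. The images of $b$ and $b'$, and of their corresponding specializations, coincide modulo the image of $b(c,\cdot)$. The assertion follows.

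(4) Suppose that a nonzero element lies in the kernel. Represent it by a map $b$ and write $b$ in the form~\eqref{EqDeg}. Take a maximal $Y$ with a nonzero component $\sum_ip_i\otimes q_i$. We may assume that the $p_i$ are linearly independent in $\overline{M}[Y]$ and that $q_1$ is nondegenerate. Let $\Lambda$ consist of those $\lambda_j$ that involve no variable from $Y$. By~(1), there are a tensor $t\in Z(\Lambda)\subseteq L^{\otimes(X\setminus Y)}$ and a functional $\varphi$ on $M'$ with $\varphi(q_1(t))\ne0$.

Substitute $t$ in $b$ and apply $1\otimes\varphi$. Each term $\lambda_jb_j$ becomes zero or degenerate. So do the other components, since their second factors depend on a variable from $Y$. Hence $\sum_i\pm\varphi(q_i(t))p_i$ is degenerate. This is a contradiction.
\end{proof}

\section{Existence of a simple superalgebra}\label{SectionProof}

\subsection{The class $\mathcal P$}

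We keep the hypotheses of Theorem~\ref{TheoremExist} and fix a nonzero multilinear identity $f$ of $\mathcal V$. Let $\mathcal P$ be the class of nonzero Lie superalgebras $L$, over arbitrary extensions of $F$, such that $\var L\subseteq\mathcal V$ and $u_i(L)=L$ for all $i$. For such $L$ we have $[L,L]=L$ and $v_k(L)=L$. The class is closed under extensions of scalars and under $L\mapsto E\otimes L$. All ultraproducts below are taken with respect to a nonprincipal ultrafilter on $\mathbb N$.

\begin{lemma}\label{LemmaTree}
For each $k$, let $a_k$ be a value of $v_k$ on homogeneous elements of a superalgebra $L_k$ with $\var L_k\subseteq\mathcal V$. If all $a_k$ are nonzero, then the element $(a_k)$ of the ultraproduct lies in a subalgebra from $\mathcal P$. In particular, $\mathcal P$ is nonempty.
\end{lemma}
\begin{proof}
Consider the rooted tree in which each vertex of level $i-1$ has $\deg u_i$ children. The evaluation of $v_k$ assigns homogeneous elements of $L_k$ to the vertices of levels $0,\ldots,k$. In the ultraproduct every vertex receives a homogeneous element, and the element at a vertex of level $i-1$ is the value of $u_i$ on its children. Let $P$ be the subalgebra generated by these elements. The ideal $u_i(P)$ contains the elements of all levels less than $i$. Since each $u_i$ occurs infinitely often, $u_i(P)=P$.
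\end{proof}

The next lemma is standard in the theory of transitive Lie algebras; cf.~\cite{Guillemin}.

\begin{lemma}\label{LemmaCompletion}
If some $L\in\mathcal P$ has a proper subalgebra of finite codimension, then the conclusion of Theorem~\ref{TheoremExist} holds.
\end{lemma}
\begin{proof}
We may assume that the field is algebraically closed and that the subalgebra $H_0$ is maximal. Put $H_{-1}=L$ and $H_{i+1}=\{a\in H_i\mid[a,L]\subseteq H_i\}$ for $i\geqslant 0$. Then $[H_i,H_j]\subseteq H_{i+j}$, and $H_i/H_{i+1}$ embeds in $\Hom(L/H_0,H_{i-1}/H_i)$. Hence $\hat L=\varprojlim L/H_i$ is linearly compact. It satisfies the identities of $\mathcal V$, and each $u_i(\hat L)$ is dense. If $\hat L$ is simple, we are done.

Otherwise let $I$ be a nonzero proper closed ideal. The maximal subalgebra $\hat H_0$ contains no nonzero ideal, so $I+\hat H_0=\hat L$. Therefore every $I+\hat H_i$ is an ideal, and it is proper for large $i$. Thus $L$ has a nonzero finite dimensional quotient. Any simple quotient of the latter is as required.
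\end{proof}

From now on we assume the following and seek a contradiction:
\begin{equation}\label{EqAssume}
\text{no $L\in\mathcal P$ has a proper subalgebra of finite codimension.}
\end{equation}

By a \textit{representation} $(L,B)$ we mean a nonzero homomorphism $\rho\colon L\to B$, where $L\in\mathcal P$ and $B$ is a unital associative superalgebra generated by $\rho(L)$. Denote by $B_{\leqslant j}$ the span of the products of at most $j$ elements of $\rho(L)$.

Let $n$ be the least degree of a nonzero multilinear associative polynomial that defines a degenerate map for some representation. Its coefficients may lie in the ground field of the representation. The number $n$ exists, since $f$ vanishes in the adjoint representation.

\subsection{Lie polynomials modulo a subalgebra}

\begin{lemma}\label{LemmaSubalgebra}
Let $H$ be a proper subalgebra of a superalgebra $L\in\mathcal P$ over a field $K$. Let $w\ne0$ be a multilinear Lie polynomial over $K$ of degree $d\leqslant n$. Then the induced map $w_H\colon L^{\otimes d}\to L/H$ is nondegenerate.
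\end{lemma}
\begin{proof}
For $d=1$ this is~\eqref{EqAssume}. Let $d\geqslant2$ and suppose the contrary. Choose a proper subalgebra $H$ and an expression $w_H=\sum_j\lambda_jb_j$ as in~\eqref{EqDeg} of the least possible type. The $b_j$ with the same set $X_j$ are linearly independent modulo degenerate maps, since otherwise the type could be lowered. Hence they can be included among the maps chosen in Lemma~\ref{LemmaDeg}(2).

Put $\Lambda=\{\lambda_j\mid X_j\ne\varnothing\}$ and $Z=Z(\Lambda)$. Then $w_H(Z)$ is finite dimensional. Let $\mathfrak a$ be the set of all forms $\sum_{\lambda\in\Lambda}\lambda\mu_\lambda$ in subsets of $\{x_1,\ldots,x_d\}$. The superalgebra $L$ acts on forms by superderivations, so
$$H'=\{y\in L\mid y\Lambda\subseteq\mathfrak a\}=\{y\in L\mid y\mathfrak a\subseteq\mathfrak a\}$$
is a subalgebra.

For $y\in L$ define $\beta_y(t)=[y,w(t)]+H=w_H(yt)$, where $t\in L^{\otimes d}$. By the Leibniz rule,
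\begin{equation}\label{EqBeta}
\beta_y=\sum_j\pm(y\lambda_j)b_j+\sum_{\lambda\in\Lambda}\lambda b'_\lambda
\end{equation}
for some maps $b'_\lambda$. We claim that
\begin{equation}\label{EqCriterion}
y\in H'\iff\dim\beta_y(Z)<\infty .
\end{equation}
The direct implication follows from~\eqref{EqBeta}. Conversely, suppose that $\beta_y(Z)$ is finite dimensional. By Lemma~\ref{LemmaDeg}(1), $\beta_y$ is the sum of a map with finite dimensional image and a map $\sum_{\lambda\in\Lambda}\lambda b''_\lambda$. Expand this expression and~\eqref{EqBeta} by Lemma~\ref{LemmaDeg}(2), and compare the coefficients of the $b_j$ with $X_j\ne\varnothing$. We obtain $y\lambda_j\in\mathfrak a$, which proves~\eqref{EqCriterion}.

If $y\in H$, then $\beta_y(Z)=y\,w_H(Z)$ is finite dimensional. Hence $H\subseteq H'$. Next, $Z_0=Z\cap\ker w_H$ has finite codimension in $Z$, and $w(Z_0)\subseteq H$ acts on $L/H$. For a fixed $t\in Z_0$, formula~\eqref{EqBeta} shows that all $\beta_y(t)$ lie in the span of finitely many values of the $b_j$. Thus $w(Z_0)$ acts by operators of finite rank. These operators satisfy $f$. By Lemma~\ref{LemmaStair}, there is $y\notin H$ with $\dim\beta_y(Z_0)<\infty$. By~\eqref{EqCriterion}, $H'\ne H$.

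Suppose $H'\ne L$. Then the same expression, read modulo $H'$, again has the least possible type. The argument above applies to $H'$ with the same set $\Lambda$ and gives $H'\ne H'$. Therefore $H'=L$.

It follows that $Z$ is an $L$-submodule of $L^{\otimes d}$ and that $I=w(Z)$ is an ideal. It is proper, since $(I+H)/H$ is finite dimensional and $L/H$ is not. The map $w_I\colon L^{\otimes d}\to L/I$ vanishes on $Z$, so $w_I=\sum_{\lambda\in\Lambda}\lambda c_\lambda$ for some maps $c_\lambda$.

Write $w=r(\ad x_1,\ldots,\ad x_{d-1})x_d$ with a nonzero multilinear associative polynomial $r$. Let $\rho$ be the homomorphism of $L$ to the quotient of $\End_K(L/I)$ by the operators of finite rank. If $\rho=0$, then the centralizer of each homogeneous element of $L/I$ has finite codimension. By~\eqref{EqAssume}, $L/I$ is then Abelian, which is impossible. Thus $\rho$ defines a representation.

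Let $\Lambda'$ consist of the forms in $\Lambda$ that do not involve $x_d$. For $t\in Z(\Lambda')\subseteq L^{\otimes(d-1)}$, the map $z\mapsto w_I(t\otimes z)$ has finite rank. So $r(t)=0$ in our representation, and $r$ is degenerate by Lemma~\ref{LemmaDeg}(1). Since $\deg r<n$, this contradicts the choice of $n$.
\end{proof}

\subsection{Products of bounded length}

\begin{lemma}\label{LemmaLength}
If a nonzero multilinear polynomial $r$ of degree $n$ is degenerate for a representation $(L,B)$, then $B=B_{\leqslant N}$ for some $N$.
\end{lemma}
\begin{proof}
The superalgebra $A=\bigoplus_jB_{\leqslant j}/B_{\leqslant j-1}$ is supercommutative and generated by the image of $L$, and $L$ acts on it by superderivations. By the Poincar\'e--Birkhoff--Witt theorem, $r$ has a nonzero leading term $\sigma=\sum_iw_{i1}\cdots w_{id}$ in the $d$th symmetric power of the free Lie algebra, for some $d\geqslant1$. It defines an $L$-equivariant map $\sigma\colon L^{\otimes n}\to A$.

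The map $r$ vanishes on some $Z(\Lambda)$. Hence $\sigma(y_1\cdots y_d\,t)=y_1\cdots y_d\,\sigma(t)=0$ for $t\in Z(\Lambda)$ and $y_\ell\in L$. By Lemma~\ref{LemmaDeg}(1), there are $A$-valued multilinear maps $b_\lambda$ such that
\begin{equation}\label{EqSigma}
\sigma\bigl(y_1\cdots y_d\,(x_1\otimes\dots\otimes x_n)\bigr)=\sum_{\lambda\in\Lambda}\lambda b_\lambda .
\end{equation}
Here the forms $\lambda$ involve only the variables $x_i$.

We claim that, for some $k$, every value $a$ of $v_k$ on homogeneous elements of $E\otimes L$ satisfies $a^k=0$ in $E\otimes A$. Suppose the contrary. Lemma~\ref{LemmaTree} gives a subalgebra $P\in\mathcal P$ of the ultrapower of $E\otimes L$ and an element of $P$ whose image in the ultrapower of $E\otimes A$ is not nilpotent. The latter ultrapower is supercommutative. So it has a homomorphism $\chi$ to a field $K'$ that annihilates the odd part and does not annihilate this element.

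Extend the scalars of $P$ to $K'$ and denote the result by $P'$. The homomorphism $\chi$ induces an even functional $\xi\ne0$ on $P'$. Equality~\eqref{EqSigma} extends to $E\otimes L$ and to its ultrapower. Apply $\chi$ to it. We see that the map $\Theta\colon P'^{\otimes n}\to(P'^{\otimes d})^*$ given by
$$\Theta(t)(y_1\otimes\dots\otimes y_d)=\pm\Bigl(\sum_i(\xi\circ w_{i1})\cdots(\xi\circ w_{id})\Bigr)(y_1\cdots y_d\,t)$$
is degenerate.

Expand $\Theta$ by the Leibniz rule. A term in which some factor $\xi\circ w_{i\ell}$ receives none of the $y$'s is degenerate. In the other terms each factor receives exactly one. Their sum is $\theta^{\otimes d}\circ\tilde\sigma$. Here $\tilde\sigma\ne0$ is the symmetric tensor corresponding to $\sigma$, and $\theta\colon P'\to P'^*$ is defined by $\theta(a)(y)=\pm\xi([y,a])$.

The kernel of $\theta$ is the stabilizer of $\xi$. It is a proper subalgebra, since $[P',P']=P'$. By Lemma~\ref{LemmaSubalgebra}, $\theta\circ w$ is nondegenerate for every nonzero multilinear Lie polynomial $w$ over $K'$ of degree at most $n$. By Lemma~\ref{LemmaDeg}(4), applied $d-1$ times, $\theta^{\otimes d}\circ\tilde\sigma$ is nondegenerate. This contradiction proves the claim.

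By Lemma~\ref{LemmaNil}, the image of $v_k(L)=L$ generates a nilpotent ideal of $A$. Hence $B_{\leqslant j}=B_{\leqslant j-1}$ for all large $j$.
\end{proof}

\subsection{A minimal representation}

We now need a representation that has no smaller quotients. The difficulty is that the ideal generated by $\rho(L)$ need not be finitely generated.

\begin{lemma}\label{LemmaNonIdentity}
There exist a representation $(L,B)$ with $B=B_{\leqslant N}$ for some $N$, and a multilinear polynomial of positive degree that is degenerate for $(L,B)$ and whose values generate an ideal containing $\rho(L)$.
\end{lemma}
\begin{proof}
Take a representation with a degenerate polynomial $r\ne0$ of degree $n$. If the values of $r$ generate an ideal containing $\rho(L)$, we are done by Lemma~\ref{LemmaLength}. Otherwise $r$ is a weak identity of a quotient representation. So there is a weak T-ideal, over an extension of $F$, that contains $r$ and the identities of $\mathcal V$, but no $v_k$.

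\textit{Step 1: a maximal weak T-ideal.} For $m=1,2,\ldots$ in turn, enlarge the field and the weak T-ideal, still avoiding all $v_k$, so that the multilinear part of degree $m$ has the greatest possible dimension. The union is a weak T-ideal $Q$ over a field $F_1$ that contains no $v_k$. By construction,
\begin{equation}\label{EqMax}
\begin{gathered}
\text{if a representation over $K\supseteq F_1$ satisfies $Q$,}\\
\text{then all its weak identities lie in $K\otimes Q$.}
\end{gathered}
\end{equation}
Apply Lemma~\ref{LemmaTree} to the Lie algebra generated by the variables in $F_1\langle X\rangle/Q$. We obtain a representation $(L,B)$ over $F_1$ that satisfies $Q$. Since $r\in Q$, Lemma~\ref{LemmaLength} gives $B=B_{\leqslant N}$ for some $N$.

\textit{Step 2: a tensor relation.} Let $R(X)$ be the multilinear part of $F_1\langle x_1,x_2,\ldots\rangle/Q$ in a finite set of variables $X$. Consider the maps
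$$\bigoplus_{Y\subseteq X}R(Y)\otimes R(X\setminus Y)\to\bigoplus_{j=0}^NR(X\cup\{z_1,\ldots,z_j\}),\qquad p\otimes q\mapsto(pz_1\cdots z_jq)_j .$$
If all of them were injective, we would have $\binom{2m}{m}c_m(Q)^2\leqslant\sum_{j=0}^Nc_{2m+j}(Q)$ for every $m$. Since $c_1(Q)=1$, this is impossible by Lemma~\ref{LemmaDoubling} with $k_i=0$. Let $\varkappa=\sum_ip_i\otimes q_i\ne0$ belong to one of the kernels. Its values in $B\otimes B^{\mathrm{op}}$ annihilate $B_{\leqslant N}=B$. Hence, by~\eqref{EqMax},
\begin{equation}\label{EqKappa}
\sum_ip_iz_1\cdots z_jq_i\equiv0\pmod Q\quad\text{for all }j\geqslant0 .
\end{equation}

\textit{Step 3: prime quotients.} Take the free associative superalgebra over $F_1$ on countably many even and countably many odd generators. Let $A$ be its quotient by the polynomials that vanish in $E\otimes B$ under all parity preserving substitutions from $E\otimes L$. Then $Q$ vanishes on the Lie superalgebra generated by the generators of $A$. Call a homogeneous $a\in A$ \textit{large} if for every $q$ some value of $a$ generates an ideal of $E\otimes B$ with nonzero $q$th power. Large elements are nonzero.

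For each $k$, the value of $v_k$ on distinct generators of suitable parities is large. Otherwise, by Lemma~\ref{LemmaNil}, $\rho(L)=\rho(v_k(L))$ would generate a nilpotent ideal, contrary to $[L,L]=L$.

If $a$ is large, then so is $ay_1\cdots y_ja$ for some $j\leqslant N$ and new generators $y_\ell$ of suitable parities. Indeed, suppose not, and let $\bar a\in E\otimes B$ be any value of $a$. Since $E\otimes E\cong E$, Lemma~\ref{LemmaNil} applies to the maps $c_1\otimes\dots\otimes c_j\mapsto\bar ac_1\cdots c_j\bar a$ on $E\otimes L$, with $q$ independent of $\bar a$. As $B=B_{\leqslant N}$, the space $\bar a(E\otimes B)\bar a$ generates a nilpotent ideal of bounded index. Then the same holds for $\bar a$, and $a$ is not large.

Starting from a large value $a_0$ of $v_k$, we obtain nonzero homogeneous elements $a_{i+1}\in a_iAa_i$. An ideal that is maximal among those containing no $a_i$ is prime. Let $A_k$ be the central closure of the quotient, defined over a field $C_k$. Let $L_k\subseteq A_k$ be the Lie superalgebra over $C_k$ generated by the images of the generators. Then $v_k$ does not vanish on $L_k$. By~\eqref{EqKappa} and Lemma~\ref{LemmaMartindale}, all values of $\varkappa$ on $L_k$ are zero in $A_k\otimes_{C_k}A_k$.

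\textit{Step 4: the ultraproduct.} The vanishing of a sum of a fixed number of decomposable tensors is a first order condition. So Lemma~\ref{LemmaTree} gives a representation $(L',B')$ over the ultraproduct $K$ of the fields $C_k$, such that $Q$ holds and all values of $\varkappa$ in $B'\otimes_KB'$ are zero. By Lemma~\ref{LemmaDeg}(4), the maps $K\otimes R(Y)\to\overline{B'}[Y]$ cannot all be injective. Thus some multilinear $r'\notin K\otimes Q$, necessarily of positive degree, is degenerate for $(L',B')$.

By~\eqref{EqMax}, $r'$ is not a weak identity of any quotient representation. Hence its values generate an ideal containing the image of $L'$. Finally, Lemma~\ref{LemmaLength} applies to $(L',B')$, because $r\in Q$.
\end{proof}

\begin{lemma}\label{LemmaMinimal}
There exists a representation $(L,B)$ such that $B=B_{\leqslant N}$ for some $N$, every nonzero ideal of $B$ contains $\rho(L)$, and $B$ is the central closure of a prime superalgebra, with $C$ as the ground field.
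\end{lemma}
\begin{proof}
Take the representation and the polynomial from Lemma~\ref{LemmaNonIdentity}. By Lemma~\ref{LemmaDeg}(3), the values of the polynomial lie in the ideal generated by finitely many elements of $\rho(L)$. So these elements generate an ideal containing $\rho(L)$. By Zorn's lemma, there is an ideal that is maximal among those not containing $\rho(L)$. Every nonzero ideal of the quotient contains the image of $L$. Since $[L,L]=L$, the quotient is prime. Pass to its central closure and extend the scalars of $L$ to $C$.
\end{proof}

\subsection{The dimension count}

\begin{lemma}\label{LemmaCorner}
For the representation from Lemma~\ref{LemmaMinimal}, there are nonzero homogeneous $p,q\in B$ with $\dim pBq<\infty$.
\end{lemma}
\begin{proof}
Call a subspace of $B$ \textit{$d$-small} if it is contained in a finite sum of subspaces $b_0\rho(L)b_1\cdots\rho(L)b_j$ with $j\leqslant d$ and homogeneous $b_i\in B$. The algebra $B$ is $N$-small, and $0$-small subspaces are finite dimensional. Choose the least $d$ such that $pBq$ is $d$-small for some nonzero homogeneous $p$ and $q$. Suppose $d\geqslant1$. The summands with $j=d$ in a sum that contains $pBq$ are the images of maps
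$$\omega_\alpha(z_1,\ldots,z_d)=b_{\alpha0}z_1b_{\alpha1}\cdots z_db_{\alpha d},\qquad1\leqslant\alpha\leqslant s .$$

The elements $\tau\in B\otimes B^{\mathrm{op}}$ such that $\tau B$ is $(d-1)$-small form an ideal. By the choice of $d$ and Lemma~\ref{LemmaMartindale}, this ideal is zero. If all maps $\tau\omega_\alpha$ are degenerate, then $\tau(pBq)$ is $(d-1)$-small by Lemma~\ref{LemmaDeg}(3). Therefore
\begin{equation}\label{EqTau}
\tau\omega_1,\ldots,\tau\omega_s\text{ are degenerate}\quad\Longrightarrow\quad\tau\cdot(p\otimes q)=0 .
\end{equation}

Choose $b\in B$ with $qbp\ne0$. Fix a finite set $\Gamma$ of homogeneous elements of $\rho(L)$ such that $b$ and all $b_{\alpha i}$ are polynomials in $\Gamma$. Let $U(X,k)\subseteq B[X]$ be spanned by the words in which each variable from $X$ occurs once and which contain at most $k$ other letters, all from $\Gamma$. For $|X|=m$, denote by $a(m,k)$ the dimension of the image of $qU(X,k)p$ in $\overline B[X]$. Then $a(0,k)\geqslant1$ for some $k$.

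\textit{Upper bound.} Move the letters from $\Gamma$ to the right. Every word becomes a linear combination of products of $\gamma_1x_1,\ldots,\gamma_mx_m$ in some order, followed by $\gamma_0$. Here $\gamma_0,\ldots,\gamma_m$ are words in $\Gamma$ of total length at most $k$, and $\gamma_1,\ldots,\gamma_m$ act by the adjoint action. There are at most $(|\Gamma|+2)^{m+k}$ such tuples of words. If $Q$ is the weak T-ideal generated by $f$, we obtain
\begin{equation}\label{EqUpper}
a(m,k)\leqslant(|\Gamma|+2)^{m+k}c_m(Q).
\end{equation}

\textit{Lower bound.} Let $|X|=2m$. For each $Y\subseteq X$ with $|Y|=m$, choose words $h_{Y,i}\in U(Y,k)$, $1\leqslant i\leqslant a(m,k)$, such that the $qh_{Y,i}p$ are linearly independent in $\overline B[Y]$. For scalars $\eta_{Y,i,j}$ consider the map
$$\tau=\sum_{Y,i,j}\eta_{Y,i,j}\,qh_{Y,i}\otimes h_{X\setminus Y,j}\,p\colon L^{\otimes X}\to B\otimes B^{\mathrm{op}} .$$
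Put $X'=X\cup\{z_1,\ldots,z_d\}$. The maps $\tau\omega_\alpha$ belong to $qU(X',2k+k_0)p$, where $k_0$ depends only on the $b_{\alpha i}$.

Suppose that all these maps are degenerate. Let $\Lambda$ consist of those forms in their expressions~\eqref{EqDeg} that involve none of the $z_\ell$. For $t\in Z(\Lambda)\subseteq L^{\otimes X}$, the maps $\tau(t)\omega_\alpha$ are degenerate in $z_1,\ldots,z_d$. By~\eqref{EqTau} and Lemma~\ref{LemmaDeg}(1), the map
$$\tau\cdot(p\otimes q)=\sum_{Y,i,j}\pm\eta_{Y,i,j}\,qh_{Y,i}p\otimes qh_{X\setminus Y,j}\,p$$
is degenerate. By Lemma~\ref{LemmaDeg}(4), all $\eta_{Y,i,j}$ are zero. Thus the linear map that sends $(\eta_{Y,i,j})$ to $(\tau\omega_\alpha)_\alpha\in\overline B[X']^s$ is injective, and
\begin{equation}\label{EqLower}
\binom{2m}{m}a(m,k)^2\leqslant s\,a(2m+d,\,2k+k_0).
\end{equation}

Iterate~\eqref{EqLower}, starting from $m=0$. After the first step we have $m=d\geqslant1$. Together with~\eqref{EqUpper}, this produces sequences that are excluded by Lemma~\ref{LemmaDoubling}. Hence $d=0$.
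\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremExist}]
Assume~\eqref{EqAssume}, and take $(L,B)$ and $q$ from Lemmas~\ref{LemmaMinimal} and~\ref{LemmaCorner}. The elements of $B$ that act on the left ideal $Bq$ with finite rank form a nonzero ideal. This ideal contains $\rho(L)$. By Lemma~\ref{LemmaStair}, there is a homogeneous $y\in Bq$, $y\ne0$, such that $\rho(L)y$ is finite dimensional. The annihilator of $y$ in $L$ is a subalgebra of finite codimension, so it equals $L$. Hence $\rho(L)By=0$, which contradicts the primeness of $B$.

Thus~\eqref{EqAssume} is false, and the theorem follows from Lemma~\ref{LemmaCompletion}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AnanyanHochster} T.~Ananyan, M.~Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, \textit{J. Amer. Math. Soc.} \textbf{33} (2020), 291--309.

\bibitem{Bahturin} Yu.\,A.~Bahturin, \textit{Identical relations in Lie algebras}, VNU Science Press, Utrecht, 1987.

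\bibitem{CantariniKac} N.~Cantarini, V.\,G.~Kac, Automorphisms and forms of simple infinite-dimensional linearly compact Lie superalgebras, \textit{Int. J. Geom. Methods Mod. Phys.} \textbf{3} (2006), 845--867.

\bibitem{ESS} D.~Erman, S.\,V.~Sam, A.~Snowden, Big polynomial rings and Stillman's conjecture, \textit{Invent. Math.} \textbf{218} (2019), 413--439.

\bibitem{Fosner} M.~Fo\v sner, On the extended centroid of prime associative superalgebras with applications to superderivations, \textit{Comm. Algebra} \textbf{32} (2004), 689--705.

\bibitem{Gordienko} A.\,S.~Gordienko, On a formula for the PI-exponent of Lie algebras, arXiv:1211.1272.

\bibitem{Guillemin} V.~Guillemin, A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras, \textit{J. Differential Geom.} \textbf{2} (1968), 313--345.

\bibitem{Higgins} P.\,J.~Higgins, Lie rings satisfying the Engel condition, \textit{Proc. Cambridge Philos. Soc.} \textbf{50} (1954), 8--15.

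\bibitem{Iltyakov} A.\,V.~Iltyakov, On finite basis of identities of Lie algebra representations, \textit{Nova J. Algebra Geom.} \textbf{1} (1992), 207--259.

\bibitem{Kac77} V.\,G.~Kac, Lie superalgebras, \textit{Adv. Math.} \textbf{26} (1977), 8--96.

\bibitem{Kac98} V.\,G.~Kac, Classification of infinite-dimensional simple linearly compact Lie superalgebras, \textit{Adv. Math.} \textbf{139} (1998), 1--55.

\bibitem{Kemer} A.\,R.~Kemer, \textit{Ideals of identities of associative algebras}, Transl. Math. Monogr. \textbf{87}, AMS, Providence, RI, 1991.

\bibitem{Martindale} W.\,S.~Martindale~III, Prime rings satisfying a generalized polynomial identity, \textit{J. Algebra} \textbf{12} (1969), 576--584.

\bibitem{MishEngel} S.\,P.~Mishchenko, On the Engel problem, \textit{Math. USSR-Sb.} \textbf{52} (1985), 53--62.

\bibitem{MishGrowth} S.\,P.~Mishchenko, Growth of varieties of Lie algebras, \textit{Russian Math. Surveys} \textbf{45} (1990), no.~6, 27--52.

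\bibitem{Petrogradsky} V.\,M.~Petrogradsky, Scale for codimension growth of Lie algebras, Lecture Notes in Pure and Appl. Math. \textbf{198}, Marcel Dekker, New York, 1998, 213--222.

\bibitem{Razmyslov} Yu.\,P.~Razmyslov, \textit{Identities of algebras and their representations}, Transl. Math. Monogr. \textbf{138}, AMS, Providence, RI, 1994.

\bibitem{Regev} A.~Regev, Existence of identities in $A\otimes B$, \textit{Israel J. Math.} \textbf{11} (1972), 131--152.

\bibitem{ZaiLie} M.\,V.~Zaicev, Integrality of exponents of growth of identities of finite-dimensional Lie algebras, \textit{Izv. Math.} \textbf{66} (2002), 463--487.

\bibitem{Zelmanov} E.\,I.~Zelmanov, Engel Lie algebras, \textit{Siberian Math. J.} \textbf{29} (1988), 777--781.

\end{thebibliography}

\end{document}
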